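\documentclass{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{MainThm}[equation]{Main Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{KLem}[equation]{Key Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Remind}[equation]{Reminder}
\newtheorem{Cons}[equation]{Construction}

\newcommand{\nc}{\newcommand}
\nc{\dmo}{\DeclareMathOperator}
\dmo{\Spc}{Spc}\dmo{\Spec}{Spec}\dmo{\supp}{supp}\dmo{\cone}{cone}
\dmo{\DM}{DM}\dmo{\DAM}{DAM}\dmo{\DTM}{DTM}\dmo{\DATM}{DATM}\dmo{\SH}{SH}
\dmo{\Hom}{Hom}\dmo{\RHom}{RHom}\dmo{\gr}{gr}\dmo{\ev}{ev}\dmo{\Res}{Res}
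\dmo{\mot}{M}\dmo{\Hm}{H}\dmo{\Der}{D}\dmo{\kos}{kos}\dmo{\chara}{char}
\nc{\cA}{\mathscr{A}}\nc{\cD}{\mathscr{D}}\nc{\cJ}{\mathscr{J}}
\nc{\cK}{\mathscr{K}}\nc{\cL}{\mathscr{L}}\nc{\cM}{\mathscr{M}}
\nc{\cN}{\mathscr{N}}\nc{\cP}{\mathscr{P}}\nc{\cQ}{\mathscr{Q}}
\nc{\cW}{\mathscr{W}}
\nc{\bbZ}{\mathbb{Z}}\nc{\bbQ}{\mathbb{Q}}\nc{\bbR}{\mathbb{R}}
\nc{\bbC}{\mathbb{C}}\nc{\bbF}{\mathbb{F}}\nc{\bbA}{\mathbb{A}}
\nc{\gp}{\mathfrak{p}}\nc{\gq}{\mathfrak{q}}
\nc{\unit}{\mathbf{1}}\nc{\sto}{\rightsquigarrow}\nc{\inv}{^{-1}}
\nc{\ideal}[1]{\langle #1\rangle}\nc{\pot}[1]{^{\otimes #1}}

\begin{document}

\title{The primes of Artin-Tate motives over any scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tensor-triangular spectrum of Artin-Tate motives over every quasi-compact quasi-separated scheme~$S$, with coefficients in every commutative ring. It consists of the spectrum of Artin motives and of three families of mixed primes, governed by the connected components of the schemes~$S[1/p]$ and of the real spectrum of~$S$. The spectrum of Artin motives is in turn glued from spectra of permutation modules over finite groups, by an analogue of Quillen's stratification for $G$-spaces. It depends only on the fundamental group when $S$ is regular, but not in general. No conjecture on algebraic $K$-theory is assumed.
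\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Balmer and Gallauer~\cite{BG22} proved that the spectrum of real Artin-Tate motives modulo~$2$ has six points, three pure and three mixed. We extend their theorem to all base schemes and all coefficients. We begin with the mixed primes and then come to the pure ones, which lead to representation theory.

\subsection*{Motivic result}

Let $S$ be a quasi-compact quasi-separated scheme and $R$ a commutative ring. Let $\DM(S;R)$ be the category of modules over $R$-linear motivic cohomology in~$\SH(S)$. Our subject is the rigid tensor-triangulated category (tt-category)
\[
\cK=\DATM(S;R),
\]
the thick subcategory generated by the motives $\mot(X)(q)$ for $X\to S$ finite \'etale and~$q\in\bbZ$. The untwisted generators span the subcategory $\cD=\DAM(S;R)$ of Artin motives. The filtration by Tate twists gives a tt-functor $\gr\colon\cK\to\cD$ retracting the inclusion. We call the primes $\gr\inv(\cA)$, for $\cA\in\Spc(\cD)$, \emph{pure} and all others \emph{mixed}.

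We write $S_r$ for the real spectrum of~$S$ and $\pi_0$ for the profinite space of connected components. The notation $\cP\sto\cQ$ means that $\cQ$ lies in the closure of~$\cP$. For a non-empty connected subset $u\subseteq S$ and $\gp\in\Spec(R)$, let $\omega(u,\gp)\in\Spc(\cD)$ consist of the Artin motives which vanish, with $\kappa(\gp)$-coefficients, at the geometric points of~$u$.

\begin{MainThm}\label{Thm:main}
The space $\Spc(\cK)$ is the disjoint union of the following subspaces, which we call strata:
\begin{itemize}
\item a copy of $\Spc(\cD)$, formed by the pure primes;
\item for each prime number~$p$, a copy of $\pi_0(S[1/p])\times\Spec(R/p)$, with points denoted $\cN(u,\gq)$;
\item a copy of $\pi_0(S_r)\times\Spec(R/2)\times\{\cM\sto\cL\}$, with points denoted $\cM(v,\gq)$ and~$\cL(v,\gq)$. The last factor is a Sierpi\'nski space.
\end{itemize}
The specializations are exactly the following.
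\begin{enumerate}[\rm(a)]
\item $\cP\sto\gr\inv(\cA)$, whenever $\cP\cap\cD\sto\cA$ in~$\Spc(\cD)$.
\item For $p\in\gp\subseteq\gq$, the prime $\cN(u,\gp)$ specializes to~$\cN(u,\gq)$. If $p=2$, then $\cL(v,\gp)$ specializes to~$\cL(v,\gq)$, and $\cM(v,\gp)$ specializes to $\cL(v,\gq)$, $\cM(v,\gq)$ and~$\cN(\bar v,\gq)$, where $\bar v\in\pi_0(S[1/2])$ is the image of~$v$.
\item $\gr\inv(\omega(u,\gp))\sto\cN(u,\gq)$, whenever $\gp\subseteq\gq$ and $\chara\kappa(\gp)=0$.
\end{enumerate}
A subset is closed if and only if it is stable under specialization and meets every stratum in a closed subset of that stratum.
\end{MainThm}

The primes $\cP\cap\cD$ in~(a) are listed in Remark~\ref{Rem:contractions}. By~\cite{Bal05}, the theorem classifies the tt-ideals of~$\cK$. For $S=\Spec(\bbR)$ and $R=\bbF_2$ it returns the six points
\[
\xymatrix@R=.5em{
\bullet && \bullet \\
\cL\ar@{-}[u] & \bullet\ar@{-}[lu]\ar@{-}[ru] & \cN\ar@{-}[u] \\
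& \cM\ar@{-}[u]\ar@{-}[lu]\ar@{-}[ru]
}
\]
with the pure primes drawn as bullets and specializations going up. So the three kinds of mixed primes found over~$\bbR$ are the only ones that ever occur.

\subsection*{Integral coefficients}

The integral spectrum was obtained in~\cite[\S\,11]{BG22} for the field of real algebraic numbers, and conjectured to be the same for the other real closed fields. This is a special case of our result.

\begin{Cor}\label{Cor:fields}
For every field~$F$, the space $\Spc(\DATM(F;\bbZ))$ consists of $\Spc(\DAM(F;\bbZ))$, one point for each prime number $p\neq\chara(F)$, and two points for each ordering of~$F$. Its fiber over $(0)\in\Spec(\bbZ)$ is a single point. The space is the same for all real closed fields.
\end{Cor}

\subsection*{Relation with modular representation theory}

It remains to describe the pure stratum. For a (pro)finite group~$G$, let $\cK(G;R)$ be the idempotent-completed bounded homotopy category of finitely generated permutation $RG$-modules. Over a field, $\cD$ is this category for the absolute Galois group. Over a scheme, $\cD$ is the filtered union of the subcategories $\DAM(T/S;R)$ generated by the $\mot(T/H)$, $H\le G$, where $T\to S$ runs through torsors under finite groups~$G$. So $\Spc(\cD)$ is the limit of their spectra.

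For $H\le G$, let $T^H$ be the set of points of the topological space~$T$ fixed by~$H$. Connecting such points by $H$-stable valuation rings yields a profinite space~$C(H)$ of `components' of~$T^H$ (Definition~\ref{Def:C}).

\begin{Thm}\label{Thm:Artin}
There is a homeomorphism
\[
\Big(\coprod_{H\le G}C(H)\times\Spc(\cK(H;R))\Big)\Big/\!\sim\ \ \xrightarrow{\ \sim\ }\ \Spc(\DAM(T/S;R)).
\]
The equivalence relation is generated by conjugation in~$G$ and by the identifications $(c,\Spc(\Res^H_{H'})(a'))\sim(c|_{H'},a')$ for $H'\le H$, $c\in C(H)$, $a'\in\Spc(\cK(H';R))$.
\end{Thm}

For $S$ regular and connected this gives $\Spc(\cD)\cong\Spc(\cK(\pi_1(S);R))$. Singularities create additional primes: Example~\ref{Exa:ten} is a scheme with fundamental group~$C_2$ whose mod-$2$ Artin motives have five primes instead of three.

The two theorems reduce the problem to the spaces $\Spc(\cK(H;R))$ for finite groups~$H$, which we do not study further. They are computed in~\cite{BG25a} when $R$ is a field; see~\cite{DG25} for noetherian rings.

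\subsection*{Motivic tt-geometry}

Peter~\cite{Pet13} treated rational coefficients under a vanishing hypothesis which holds for number fields. Gallauer~\cite{Gal19} treated Tate motives over algebraically closed fields, and~\cite{BG25b} Artin motives over all fields. The closest earlier result is due to Schemeil and Sparks~\cite[Thm.\,D]{SS26}. It is the case of Theorem~\ref{Thm:main} where $S$ is the spectrum of a field and $R=\bbF_p$ with $p$ invertible in that field. Their integral statement concerns Tate motives, inverts the exponential characteristic, and assumes that the rational spectrum is a point. Over schemes, Fuhrmann~\cite{Fuh26} identifies Artin motives with permutation modules for~$\pi_1(S)$ in the setting of Nisnevich sheaves with transfers. Our motives satisfy cdh descent, which accounts for the different behavior on singular schemes.

\subsection*{Proof outline}

Every prime comes from a residue field of~$S$ and a residue field of~$R$ (Proposition~\ref{Prop:fibers}). The main task is to decide when primes coming from different points coincide or specialize to one another. Part~\ref{part:I} does this for Artin motives. The model is Quillen's description of the equivariant cohomology of a $G$-space~\cite{Qui71}, and the key step constructs idempotents by cdh descent. Part~\ref{part:II} deals with the mixed primes. Over a field and modulo~$p$ we follow the strategy of~\cite{SS26}, with a short proof that covers all coefficient fields and equal characteristic. Rationally we adapt the nilpotence theorem of Voevodsky~\cite{Voe95} and Voisin for algebraically trivial cycles, in the form given by Kimura~\cite{Kim05}.

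\section{Background and notation}

All schemes are quasi-compact and quasi-separated. Fields count as henselian valuation rings.

\begin{Remind}\label{Rmd:tt}
Let $\cK$ be a rigid tt-category. Its spectrum~\cite{Bal05} is a spectral space in which $\cP\sto\cQ$ means $\cQ\subseteq\cP$. The patch (constructible) topology is compact Hausdorff. The sets $\supp(x)\smallsetminus\supp(y)$ with $x\notin\cP$ and $y\in\cP$ form a basis of patch neighborhoods of~$\cP$. A subset of a spectral space is closed if and only if it is patch-closed and stable under specialization. Hence a spectral map along which specializations lift is closed, and a spectral bijection that reflects specializations is a homeomorphism.

Let $\xi_y\colon w\to\unit$ be the fiber of the coevaluation $\unit\to y\otimes y^\vee$. By~\cite{Bal05} and \cite[\S\,2]{Bal18},
\begin{equation}\label{eq:xi}
\supp(x)\subseteq\supp(y)\iff x\in\ideal{y}\iff \xi_y\pot{n}\otimes x=0\text{ for }n\gg0.
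\end{equation}
Faithful tt-functors out of~$\cK$ are surjective on spectra~\cite[Cor.\,1.8]{Bal18}, and $\Spc$ turns filtered colimits into limits~\cite[\S\,8]{Gal18}. If $\cK$ is $R$-linear, we say that $\cP$ lies \emph{over} $\{a\in R\mid\cone(a)\notin\cP\}$. This defines a spectral map to~$\Spec(R)$; see~\cite{Bal10}.
\end{Remind}

We need a version for families of the surjectivity criteria in~\cite{Bal18} and~\cite[\S\,7]{BG22}.

\begin{Lem}\label{Lem:family}
Let $I$ be a quasi-compact space, $(F_i\colon\cK\to\cK_i)_{i\in I}$ a family of tt-functors between rigid tt-categories, and $t\in\cK$. Suppose that for every morphism~$f$ the set $\{i\mid F_i(f)=0\}$ is open, and that if this set is all of~$I$ then $f\pot{m}\otimes t=0$ for some~$m$. Then the images of the maps $\Spc(F_i)$ cover~$\supp(t)$.
\end{Lem}

\begin{proof}
Let $\cP$ lie in none of these images, which are patch-closed. For each~$i$ there are $x_i\notin\cP$ and $y_i\in\cP$ with $F_i(x_i)\in\ideal{F_i(y_i)}$. By~\eqref{eq:xi} we have $F_j(x_i)\in\ideal{F_j(y_i)}$ for all $j$ near~$i$. Choose a finite subcover, and let $x\notin\cP$ be the tensor product of the corresponding~$x_i$ and $y\in\cP$ the sum of the~$y_i$. Then $F_j(x)\in\ideal{F_j(y)}$ for all~$j$. By quasi-compactness there is a single $n$ such that all $F_j$ kill $\xi_y\pot{n}\otimes x$. The hypothesis and~\eqref{eq:xi} give $x\pot{m}\otimes t\in\ideal{y}\subseteq\cP$. So $t\in\cP$.
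\end{proof}

\begin{Remind}\label{Rmd:DM}
Let $\DM(S;\bbZ)$ be the $\infty$-category of modules in~$\SH(S)$ over the motivic cohomology spectrum of~\cite{Spi18,BEM25}, which is pulled back from~$\Spec(\bbZ)$. Let $\DM(S;R)$ be its extension of scalars to~$R$. We write $\Hm^{n,q}(S;R)=\Hom(\unit,\unit(q)[n])$. We shall use the following facts.
\begin{enumerate}[(M1)]
\item The unit is compact. For a closed immersion~$i$ with quasi-compact open complement~$j$ there is a localization triangle $j_!j^*\to\mathrm{id}\to i_*i^*$. For $\pi\colon X\to S$ finite \'etale, $\pi_*$ is a two-sided adjoint of~$\pi^*$ and $\mot(X)=\pi_*\unit$ is self-dual. The functors $j_!$, $i_*$, $\pi_*$ satisfy base change and projection formulas. Compact objects satisfy \emph{continuity}: a cofiltered limit of schemes with affine transition maps yields a filtered colimit of categories. For $E\in\DM(S;R)$, the presheaf $Y\mapsto\RHom(\unit_Y,E_Y)$ satisfies cdh descent. See~\cite[App.\,C]{Hoy14} and~\cite{Cis13,BEM25}.
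\item $\Hm^{n,q}(S;R)=0$ for $q<0$, and $\Hm^{n,0}(S;R)=\Hm^n_{\mathrm{cdh}}(S;R)$. See~\cite[\S\,1]{BEM25}.
\item For a field~$F$, the group $\Hm^{n,q}(F;R)$ vanishes for $n>q$, and $\bigoplus_q\Hm^{q,q}(F;R)=K^{\mathrm M}_*(F)\otimes R$. If $\chara(F)=p$ then $\Hm^{n,q}(F;\bbF_p)=0$ for $n\ne q$ (Geisser--Levine). If $V$ is a henselian valuation ring with $p\in V^\times$ then $\Hm^{n,q}(V;\bbF_p)$ is $\Hm^n_{\textrm{\'et}}(V;\mu_p\pot{q})$ for $n\le q$, compatibly with products, and vanishes for $n>q$ (Rost--Voevodsky). See~\cite{MVW06} and~\cite[Thm.\,1.1]{BEM25}.
\item Over a field whose exponential characteristic is invertible in~$R$, we recover Voevodsky's motives~\cite{CD15}, with their \'etale and $p$-adic realizations~\cite{CD16}.
\item Henselian valuation rings are the points of the cdh topology~\cite{GK15,EHIK21}. They have no higher cdh cohomology. A family of finitely presented $S$-schemes generates a covering sieve if every map $\Spec(V)\to S$ from a henselian valuation ring lifts to one of its members.
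\item Let $\rho\in\Hm^{1,1}(\bbZ;\bbZ)$ be the class of~$-1$; note that $2\rho=0$. For $S$ noetherian of finite dimension, $\SH(S)[\rho\inv]$ is the category of sheaves of spectra on~$S_r$, compatibly with tensor and pull-back~\cite{Bac18}. As $\Spec(\bbZ)_r$ is a point, $\DM(S;R)[\rho\inv]$ is the category of sheaves of modules over a constant commutative ring spectrum. The stalk at $\alpha\in S_r$ is the pull-back to the associated real closed field~$\kappa(\alpha)$.
\end{enumerate}
\end{Remind}

\begin{Not}
Besides $\DATM(S;R)$, $\DAM(S;R)$ and $\DAM(T/S;R)$ from the introduction, we use the thick subcategory $\DTM(S;R)$ generated by the~$\unit(q)$. All of them are rigid, consist of compact objects and satisfy continuity.
\end{Not}

\begin{Prop}\label{Prop:fibers}
Every prime of $\DATM(S;R)$, and of any rigid tt-subcategory, is the preimage of a prime of $\DATM(\kappa(s);\kappa(\gq))$ for some $s\in S$ and $\gq\in\Spec(R)$.
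\end{Prop}

\begin{proof}
The case of subcategories follows from the other by Reminder~\ref{Rmd:tt}. We apply Lemma~\ref{Lem:family} twice, with $t=\unit$.

First let $I=S$ with the patch topology. The openness condition follows from continuity, since $\Spec\kappa(s)$ is a limit of finitely presented locally closed subschemes. Suppose that $f\colon x\to y$ vanishes at every point but is not $\otimes$-nilpotent. By localization we may assume $S$ reduced. By continuity and Zorn's lemma there is a minimal reduced closed subscheme~$Z$ on which $f$ is not $\otimes$-nilpotent, and we replace $S$ by~$Z$. The local ring at a generic point is a field, so $f$ vanishes on a non-empty affine open $j\colon U\to S$. By minimality some $f\pot{n}$ vanishes on the complement, hence factors through $j_!j^*y\pot{n}$. Since $f\otimes j_!(-)=j_!(j^*f\otimes-)=0$, we get $f\pot{(n+1)}=0$, a contradiction.

Next let $I=\Spec(R)$ with the patch topology. By duality consider $f\colon\unit\to y$. It corresponds to a map $\tilde f\colon R\to\RHom(\unit,y)$ in~$\Der(R)$, compatibly with extension of scalars. This gives openness as before. If $\tilde f$ vanishes over every~$\kappa(\gq)$ then it is $\otimes$-nilpotent by~\cite[Thm.\,3.6]{Tho97}. So is~$f$, because $\RHom(\unit,-)$ is lax monoidal.
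\end{proof}

The next lemma lets us use mod-$p$ objects with arbitrary coefficients. Compare \cite[App.\,B]{Gal19}.

\begin{Lem}\label{Lem:flat}
For $x\in\DATM(S;\bbF_p)$ let $x^\flat$ be obtained by restricting scalars to~$\bbZ$ and then extending them to~$R$. Then $x^\flat\in\DATM(S;R)$, and likewise for $\DAM(T/S;-)$. For every homomorphism $R\to k$ to a field of characteristic~$p$, the objects $x^\flat\otimes_Rk$ and $x\otimes_{\bbF_p}k$ generate the same thick subcategory.
\end{Lem}

\begin{proof}
The first claim holds since $(\mot(X)(q))^\flat=\mot(X)(q)\otimes\cone(p)$. For the second we may take $R=k=\bbF_p$. The triangle of bimodules $\bbF_p[1]\to\bbF_p\otimes^{\mathrm L}_{\bbZ}\bbF_p\to\bbF_p$ gives a natural triangle $x[1]\to x^\flat\to x\xrightarrow{\theta}x[2]$. The counit $x^\flat\to x$ splits when $x$ is defined over~$\bbZ$. So $\theta$ vanishes on generators and is therefore nilpotent, under composition, on every object. Thus $x$ and $\cone(\theta_x)=x^\flat[1]$ generate the same thick subcategory.
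\end{proof}

\part{Artin motives}\label{part:I}

In this part $G$ is a finite group and $T\to S$ is a $G$-torsor. We abbreviate $\cD_T=\DAM(T/S;R)$ and $\cK(H)=\cK(H;R)$.

\section{Fixed points of a torsor}

\begin{Cons}\label{Cons:Phi}
For a finite $G$-set $X$ put $T_X=(T\times X)/G$. By~(M1) and~(M2), the space of maps $\mot(T_X)\to\mot(T_Y)$ is discrete and consists of the locally constant $R$-valued functions on~$T_{X\times Y}$. Composition and tensor product are those of matrices, as one checks at geometric points. So $R(X)\mapsto\mot(T_X)$ is an additive tensor functor into the $\infty$-category~$\DM(S;R)$. It extends to complexes and gives a tt-functor
\[
\Phi\colon\cK(G)\to\cD_T,
\]
compatible with pull-back in~$S$ and with restriction to subgroups.

Suppose that $S=\Spec(V)$ for a henselian valuation ring~$V$ and that $T$ is connected. Then each $T/H$ is again the spectrum of a henselian valuation ring. By~(M2) and~(M5), $\Phi$ is an equivalence. Also every fiber of $T\to S$ is a single point, since the points of~$T$ are totally ordered and those in one fiber are incomparable.

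Return to the general case and let $t\in T^H$. The fiber of $T\to T/H$ through~$t$ is the connected $H$-torsor $\Spec\kappa(t)\to\Spec\kappa(t)^H$. Pulling back to~$\kappa(t)^H$ and inverting~$\Phi$, we obtain a tt-functor
\[
\ev^H_t\colon\cD_T\to\cK(H).
\]
We have $\ev^H_t\circ\Phi\cong\Res^G_H$ and $\Res^H_{H'}\circ\ev^H_t\cong\ev^{H'}_t$ for $H'\le H$. The construction commutes with conjugation in~$G$.
\end{Cons}

\begin{Def}\label{Def:C}
An \emph{$H$-arc} is the image in~$T$ of a connected scheme of the form $T\times_{T/H}\Spec(V)$, with $V$ a henselian valuation ring. By the above, it lies in~$T^H$. The subset $T^H\subseteq T$ is closed in the patch topology, hence profinite. We call $A\subseteq T^H$ \emph{saturated} if it is clopen in that topology and every $H$-arc lies in~$A$ or in its complement. Let $C(H)$ be the Stone space of the Boolean algebra of saturated subsets. It is a quotient of~$T^H$.

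For $H'\le H$ every $H$-arc is an $H'$-arc, so we get a map $C(H)\to C(H')$, written $c\mapsto c|_{H'}$. Each $g\in G$ gives a map $C(H)\to C(gHg\inv)$. Note that $C(1)=\pi_0(T)$, since a constructible set is clopen exactly when it is stable under specialization and generization.
\end{Def}

\begin{Prop}\label{Prop:phi}
The rule $(t,a)\mapsto(\ev^H_t)\inv(a)$ defines a spectral map
\[
\varphi_H\colon C(H)\times\Spc(\cK(H))\to\Spc(\cD_T).
\]
These maps are jointly surjective and respect the relation of Theorem~\ref{Thm:Artin}.
\end{Prop}

\begin{proof}
Fix $x\in\cD_T$ and consider the isomorphism class of $\ev^H_t(x)$ as a function of $t\in T^H$. Over~$T/H$, the objects $x$ and $\Phi(\ev^H_t(x))$ are isomorphic at the image of~$t$. By continuity they are isomorphic on a constructible subscheme through that point. So our function is locally constant in the patch topology. It is constant on $H$-arcs, since $\Phi$ is an equivalence over~$V$ and over each of its residue fields. It therefore has finitely many level sets, all saturated. This shows that $\varphi_H$ is well defined and that $\varphi_H\inv(\supp x)$ is a finite union of products of a clopen set and a support.

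For $t\in T$ above $s\in S$, the pull-back of~$\cD_T$ to~$\kappa(s)$ factors through $\ev^H_t$, where $H$ is the stabilizer of~$t$. So surjectivity follows from Proposition~\ref{Prop:fibers}. The last claim follows from Construction~\ref{Cons:Phi}.
\end{proof}

We now show that the spectrum can tell components apart. For a normal subgroup $N\le G$ consider the open set
\[
U_N=\{\cP\in\Spc(\cD_T)\mid \mot(T/H)\in\cP\text{ for all }H\not\supseteq N\}.
\]
If $\varphi_H(t,a)\in U_N$ then $H\supseteq N$, because $\Res^G_HR(G/H)$ has the unit as a summand. In particular $t\in T^N$.

\begin{KLem}\label{Lem:separation}
Let $N\le G$ be normal and let $A\subseteq T^N$ be saturated and $G$-stable. There is a clopen subset of~$U_N$ which contains a given point $\varphi_H(t,a)\in U_N$ if and only if $t\in A$.
\end{KLem}

\begin{proof}
As $A$ is $G$-stable, there is a constructible $B\subseteq S$ whose preimage in~$T^N$ is~$A$. For an $S$-scheme~$Y$ let $\cJ_Y\subseteq\DAM(T_Y/Y;R)$ be the tt-ideal generated by the $\mot(T_Y/H)$ with $H\not\supseteq N$. Let $E$ be the finite localization of the unit away from~$\cJ_S$. It is a commutative algebra in $\mathrm{Ind}(\cD_T)\subseteq\DM(S;R)$ and its formation commutes with pull-back. Hence $\Hom(\unit_Y,E_Y)$ is the endomorphism ring of the unit in $\DAM(T_Y/Y;R)/\cJ_Y$. Let $I(Y)$ be the set of idempotents of this ring. Taking idempotents commutes with limits of commutative ring spectra, being corepresented by the product of two copies of the sphere. So $I$ is a cdh sheaf of sets by~(M1).

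Call $e\in I(Y)$ \emph{good} if for every $y\in Y$ its image in $I(\kappa(y))$ equals~$1$ when $y$ maps into~$B$ and equals~$0$ otherwise. Goodness is preserved by pull-back. It can be tested on a cdh cover, since residue fields lift to such covers. An idempotent is determined by the clopen subset of the spectrum on which it is invertible. So by Proposition~\ref{Prop:fibers} each $I(Y)$ has at most one good element. Consequently good elements which exist cdh-locally glue to a good element of~$I(S)$, and its locus of invertibility in~$U_N$ is the required set.

For local existence we use~(M5). Let $\Spec(V)\to S$ be given with $V$ a henselian valuation ring, and let $H$ be the stabilizer of a connected component of~$T_V$. If $H\not\supseteq N$ then $\Spec(V)$ lifts to $Y=T/H$. There $\cJ_Y$ contains the unit, so $E_Y=0$ and the only idempotent is good. If $H\supseteq N$ then the image of our component is an $N$-arc. As $A$ is saturated, $\Spec(V)$ maps entirely into~$B$ or entirely into its complement. These sets are constructible, so the same holds for some finitely presented $Y\to S$ to which $\Spec(V)$ lifts. Then $1$, respectively~$0$, is good over~$Y$.
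\end{proof}

\section{Spectrum of Artin motives}

The first lemma is an instance of Balmer's results on separable extensions~\cite{Bal16}.

\begin{Lem}\label{Lem:going-up}
Let $H\le G$ and $\pi\colon S'=T/H\to S$. The map
\[
\Spc(\pi^*)\colon\Spc(\DAM(T/S';R))\to\Spc(\cD_T)
\]
sends $\supp(x)$ onto $\supp(\pi_*x)$ for every~$x$. It is closed.
\end{Lem}

\begin{proof}
One inclusion holds because $x$ is a summand of $\pi^*\pi_*x$. If $\cP$ is not in the image of~$\supp(x)$, which is patch-closed, there are $z\notin\cP$ and $y\in\cP$ with $x\otimes\pi^*z\in\ideal{\pi^*y}$. The projection formula gives $\pi_*x\otimes z\in\ideal{y}$, so $\pi_*x\in\cP$. Every closed set is a filtered intersection of supports, and images commute with such intersections by patch compactness.
\end{proof}

Every finite group is the Galois group of some field extension. So Proposition~\ref{Prop:fibers} and Lemmas~\ref{Lem:flat} and~\ref{Lem:going-up} apply to the categories~$\cK(G)$. In particular $\Spc(\Res^H_{H'})$ has image $\supp(R(H/H'))$. Call $a\in\Spc(\cK(H))$ \emph{primitive} if it contains $R(H/H')$ for all proper subgroups $H'<H$. Then every pair $(c,a)$ in Theorem~\ref{Thm:Artin} is equivalent to one with $a$ primitive.

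\begin{Remind}\label{Rmd:BG}
Let $k$ be a field of characteristic~$p$. By~\cite[\S\,7]{BG25a}, see also~\cite[\S\,3]{BG25b}, every prime $b$ of $\cK(G;k)$ is pulled back from a prime of $\Der_{\mathrm b}(k(N_G(Q)/Q))$ along modular $Q$-fixed points, for some $p$-subgroup~$Q$. Modular fixed points commute with restriction. For $N\le G$, the tensor induction of $\bbF_p\xrightarrow{1}\bbF_p$ from $N$ to~$G$ is an object $\kos_G(N)\in\cK(G;\bbF_p)$ with $\kos_G(N)\otimes\bbF_p(G/N)=0$. Its extension to~$k$ belongs to~$b$ if and only if $Q$ is conjugate to a subgroup of~$N$.
\end{Remind}

\begin{Lem}\label{Lem:normal}
Let $a\in\Spc(\cK(G))$ be primitive and let $N\le G$. If the closure of~$a$ meets $\supp(R(G/N))$ then $N$ is normal in~$G$.
\end{Lem}

\begin{proof}
By Proposition~\ref{Prop:fibers}, $a$ comes from a prime $b$ of $\cK(G;k)$ for a residue field $k$ of~$R$, and $b$ is primitive. If $\chara(k)=0$ then $k$ is a summand of~$kG$, which forces $G=1$. Otherwise let $Q$ be as in Reminder~\ref{Rmd:BG}. The spectrum of $\Der_{\mathrm b}(k(N_G(Q)/Q))$ is that of the cohomology ring, so by~\cite{Qui71} our prime comes from an elementary abelian subgroup $H/Q\le N_G(Q)/Q$. Then $b$ comes from~$\cK(H;k)$, and $H=G$ by primitivity. So $Q$ is normal and $G/Q$ is abelian.

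It remains to see that $Q\le N$. If not, Lemma~\ref{Lem:flat} shows that $a$ lies in the support of $\kos_G(N)^\flat$. This closed set is disjoint from $\supp(R(G/N))$, since $\kos_G(N)^\flat\otimes R(G/N)=0$. That contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Artin}]
By Proposition~\ref{Prop:phi} we have a continuous surjection. We show that it is injective and that each $\varphi_H$ is closed.

Suppose $\varphi_{H_1}(c_1,a_1)=\varphi_{H_2}(c_2,a_2)$ with $a_1,a_2$ primitive. This prime does not contain $\mot(T/H_2)$, so $a_1$ does not contain $\Res^G_{H_1}R(G/H_2)$. By primitivity $H_1$ has a fixed point on~$G/H_2$. By symmetry the two subgroups are conjugate, and we may assume $H_1=H_2=H$. Let $\pi\colon S'=T/H\to S$ and let $\cP_1,\cP_2$ be the primes of $\DAM(T/S';R)$ defined by the two pairs. They have the same image under $\Spc(\pi^*)$ and contain all $\mot(T/H')$ for $H'<H$. Modulo those objects, base change gives
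\[
\pi^*\pi_*x\cong\bigoplus_{g\in N_G(H)/H}g^*x.
\]
So for every $x\notin\cP_1$ some translate of~$\cP_2$ under~$N_G(H)$ lies in~$\supp(x)$. These supports form a filtered family whose intersection is the closure of~$\cP_1$, and there are finitely many translates. Hence $\cP_1\sto g\cP_2$ for some $g\in N_G(H)$. By symmetry $\cP_1\sto g\cP_2\sto g'\cP_1$ for some~$g'$. As $g'$ has finite order, these are equalities. After conjugating we may assume $\cP_1=\cP_2$, and we replace $(S,G)$ by~$(S',H)$. Now $a_1=\Phi\inv(\cP_1)=a_2$, and $c_1=c_2$ by Key Lemma~\ref{Lem:separation} for $N=G$. This proves injectivity.

For closedness let $\cP=\varphi_H(c,a)\sto\cP'$. It suffices to find $a\sto a''$ with $\cP'=\varphi_H(c,a'')$. Passing to a subgroup, we may assume $a$ primitive. By Lemma~\ref{Lem:going-up} we can lift the specialization to~$T/H$, so we may also assume $H=G$. Write $\cP'=\varphi_N(c',a')$ with $N\le G$ and $a'$ primitive, and put
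\[
a''=\Phi\inv(\cP')=\Spc(\Res^G_N)(a').
\]
Then $a=\Phi\inv(\cP)\sto a''\in\supp(R(G/N))$. So $N$ is normal by Lemma~\ref{Lem:normal}. By primitivity of $a$ and~$a'$, both $\cP$ and $\cP'$ lie in~$U_N$. The point $c|_N\in C(N)$ is fixed by~$G$. If it differed from~$c'$, it would have a $G$-stable clopen neighborhood avoiding~$c'$. Key Lemma~\ref{Lem:separation} would then give a clopen subset of~$U_N$ containing $\cP$ but not~$\cP'$, which is impossible. So $c'=c|_N$ and $\cP'=\varphi_G(c,a'')$.
\end{proof}

\part{Artin-Tate motives}\label{part:II}

From now on $\cK=\DATM(S;R)$ and $\cD=\DAM(S;R)$.

\section{Pure primes and mixed primes}

\begin{Cons}\label{Cons:gr}
By~(M2) there are no non-zero maps from $\cD(m)$ to $\cD(n)$ for $m>n$. Consider the finite decreasing filtrations in~$\DM(S;R)$ whose $n$-th graded piece lies in~$\cD(n)$ for every~$n$. By this orthogonality, forgetting the filtration is an equivalence from such filtered objects to~$\cK$; compare~\cite{Lev93}. They are stable under Day convolution, and both the underlying object and the associated graded are symmetric monoidal. Since the switch on~$\unit(1)$ is the identity, we get a tt-functor
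\[
\gr\colon\cK\to\cD,\qquad x\mapsto\textstyle\bigoplus_n\gr^n(x)(-n),
\]
natural in $S$ and~$R$. It is the identity on~$\cD$, and $x\in\ideal{\gr(x)}$ for every $x\in\cK$.

Let $\cK^+$ be the thick subcategory generated by the $\cD(n)$ for $n\ge1$. A map $f\colon\unit\to x$ lifts uniquely to the zeroth step of the filtration of~$x$. If $\gr(f)=0$, it lifts to the first step, and so factors through an object of~$\cK^+$.
\end{Cons}

\begin{Not}
Let $p$ be a prime. The canonical generator of $\mu_p\pot{(p-1)}$ is a class in $\Hm^{0,p-1}(\bbZ[1/p];\bbF_p)$. The mod-$p$ motivic cohomology of~$\bbF_p$ vanishes in negative degrees, so by the localization sequence~\cite{Gei04,Spi18} this class extends to the \emph{Bott element}
\[
\beta\colon\unit\to\unit(p-1)\qquad\text{in }\DM(\bbZ;\bbF_p).
\]
It vanishes over~$\Spec(\bbF_p)$ by~(M3). For $z=\beta,\rho$ or~$\beta\rho$, the quotient by $\ideal{\cone(z)}$ is obtained by inverting~$z$ on graded morphism groups; see~\cite{Bal10} and~\cite[\S\,6]{BG22}.
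\end{Not}

\begin{Remind}\label{Rmd:models}
Let $F$ be a field and $k$ a field of characteristic~$p$.

Suppose $\chara(F)\ne p$ and let $\Gamma$ be the absolute Galois group. By~(M3), \'etale realization embeds $\DATM(F;k)[\beta\inv]$ fully faithfully into the bounded derived category $\Der_{\mathrm b}(\Gamma;k)$ of finite-dimensional discrete representations. So $\cN=\ideal{\cone(\beta)}$ is the kernel of a tt-functor to~$\Der_{\mathrm b}(k)$. It is prime and compatible with extensions of~$F$. If $F$ is algebraically closed, the localization is generated by~$\unit$, with graded endomorphism ring~$k$.

Suppose $F$ real closed and $p=2$. Then $\Hm^{*,*}(F;k)=k[\beta,\rho]$. Inverting $\rho$ kills $\mot(\bar F)$ and identifies $\unit(1)$ with~$\unit[-1]$. So $\DATM(F;k)[\rho\inv]$ is generated by~$\unit$, whose graded endomorphism ring $k[\beta/\rho]$ is a graded principal ideal domain. Its objects are thus sums of shifts of $\unit$ and of the~$\cone(\beta^n)$. Hence exactly two primes contain~$\cone(\rho)$, namely
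\[
\cL=\ideal{\cone(\rho)}\qquad\text{and}\qquad\cM=\ideal{\cone(\rho),\cone(\beta)}.
\]
Clearly $\cM\sto\cL$ and $\cM\sto\cN$. For $k=\bbF_2$ these are the primes $\cL_0,\cM_0,\cN_0$ of~\cite{BG22}.
\end{Remind}

\begin{Def}\label{Def:mixed}
For $s\in S[1/p]$ and $\gq\in\Spec(R/p)$, let $\cN(s,\gq)\in\Spc(\cK)$ be the preimage of~$\cN$ under $\cK\to\DATM(\kappa(s);\kappa(\gq))$. For $\alpha\in S_r$ and $\gq\in\Spec(R/2)$, let $\cL(\alpha,\gq)$ and $\cM(\alpha,\gq)$ be the preimages of $\cL$ and $\cM$ under $\cK\to\DATM(\kappa(\alpha);\kappa(\gq))$. For any $s\in S$ and $\gq\in\Spec(R)$, let $\omega(s,\gq)$ be the kernel of $\cD\to\DAM(\overline{\kappa(s)};\kappa(\gq))=\Der_{\mathrm b}(\kappa(\gq))$. All these primes lie over~$\gq$.
\end{Def}

\begin{Rem}\label{Rem:contractions}
We have $\cN(s,\gq)\cap\cD=\omega(s,\gq)$. For $k=\kappa(\gq)$ of characteristic~$2$, the category $\DAM(\kappa(\alpha);k)=\cK(C_2;k)$ has the three primes $\ideal{kC_2}$, $\ideal{kC_2,\mathrm S}$ and~$\ideal{\mathrm S}$, where $\mathrm S$ is the acyclic complex $k\to kC_2\to k$; see~\cite[\S\,3]{BG22}. The primes $\cL(\alpha,\gq)\cap\cD$ and $\cM(\alpha,\gq)\cap\cD$ are the preimages of the first and of the second. Indeed, inverting $\rho$ kills~$kC_2$ and inverting $\beta$ kills~$\mathrm S$, whereas $\mathrm S[\rho\inv]\neq0$ by~\cite[\S\S\,8, 10]{BG22} and extension of scalars.
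\end{Rem}

\begin{Prop}\label{Prop:constant}
For fixed~$\gq$, the prime $\omega(s,\gq)$ depends only on the component of $s$ in~$S$, the prime $\cN(s,\gq)$ only on its component in~$S[1/p]$, and $\cL(\alpha,\gq)$ and $\cM(\alpha,\gq)$ only on the component of $\alpha$ in~$S_r$.
\end{Prop}

\begin{proof}
The claim on~$\omega$ is Proposition~\ref{Prop:phi} for $H=1$. For the others we can take $R=k=\kappa(\gq)$ and test membership of one object~$x$ at a time. By continuity we may then assume $S$ of finite type over~$\bbZ$.

Points in one component of $S[1/p]$ are now linked by finitely many specializations. Each specialization is realized by a valuation ring~$V$ over~$S[1/p]$ with algebraically closed fraction field. Such a ring is strictly henselian. By~(M3), the functors from $\DATM(V;k)$ to the fraction field and to the residue field are equivalences. They preserve~$\beta$, which gives the claim on~$\cN$.

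By~(M6), $x[\rho\inv]$ is a dualizable sheaf on~$S_r$. Morphisms between the stalks at~$\alpha$ of two dualizable sheaves are the germs of morphisms between the sheaves. So $x[\rho\inv]$ is isomorphic near~$\alpha$ to the constant sheaf on its stalk. Membership of $x$ in $\cL(\alpha,\gq)$ or in $\cM(\alpha,\gq)$ depends only on this stalk, and is thus locally constant in~$\alpha$.
\end{proof}

This justifies the notation of the introduction.

\begin{Lem}\label{Lem:nakayama}
Let $p\in\gp\subseteq\gq$. Then $\cN(s,\gp)\sto\cN(s,\gq)$. If $p=2$, then also $\cL(\alpha,\gp)\sto\cL(\alpha,\gq)$ and $\cM(\alpha,\gp)\sto\cM(\alpha,\gq)$.
\end{Lem}

\begin{proof}
In the three cases let $(F,z)$ be $(\overline{\kappa(s)},\beta)$, $(\kappa(\alpha),\rho)$ and $(\kappa(\alpha),\beta\rho)$. Choose a valuation ring $R'$ over~$R$ with generic point over~$\gp$ and closed point over~$\gq$, and let $k$ be its residue field. For $x\in\DATM(F;R')$ put $\Lambda(x)=\RHom(\unit,x[z\inv])\in\Der(R')$. This commutes with extension of scalars. As in Reminder~\ref{Rmd:models}, the localization at~$z$ is generated by~$\unit$, and each cohomology group of $\Lambda(\unit)$ is $R'$ or zero. So $\Lambda$ detects the vanishing of~$x[z\inv]$, and each $\Hm^n(\Lambda(x))$ is finitely presented because $R'$ is coherent. As $R'$ has weak dimension at most one, $\Hm^n(\Lambda(x))\otimes k$ injects into $\Hm^n(\Lambda(x)\otimes^{\mathrm L}k)$. By Nakayama's lemma, if $x[z\inv]$ vanishes over~$k$ then it vanishes over~$R'$, hence over its fraction field. Since extension of the coefficient field is conservative, the claim follows.
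\end{proof}

\section{Spectrum over a field}

In this section $F$ and $k$ are fields and $\cK=\DATM(F;k)$. For $k=\bbF_p$ and $\mu_p\subset F$ of order~$p$, the next statement is proved in~\cite{SS26}, extending the key lemma of~\cite[\S\,7]{BG22}. We use the Milnor weight structure introduced in~\cite{SS26}.

\begin{Lem}\label{Lem:nil-p}
Let $\chara(k)=p>0$ and $t=\cone(\rho)\otimes\cone(\beta)$. If $\gr(f)=0$ then $f\pot{n}\otimes t=0$ for some~$n$.
\end{Lem}

\begin{proof}
Let $\cW_m$ be the closure under extensions and summands of the objects $\mot(X)(q)[q+i]$ with $i\le m$. Then $\cW_m\otimes\cW_n\subseteq\cW_{m+n}$, and every object lies in some~$\cW_m$. By~(M3), $\beta\colon\Hm^{n,q}(X;k)\to\Hm^{n,q+p-1}(X;k)$ is bijective for $n<q$; if $\chara(F)=p$ both groups vanish. Therefore
\begin{equation}\label{eq:vanishing}
\Hom(\unit,w\otimes\cone(\beta))=0\qquad\text{for all }w\in\cW_{-2}.
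\end{equation}

By duality and Construction~\ref{Cons:gr} we may assume $f\colon\unit\to x$ with $x\in\cK^+$. Since $\Hm^{n,q}(X;k)=0$ for $n>q$, the category $\cK^+$ has a bounded weight structure whose heart consists of the summands of sums of objects $\mot(X)(q)[q]$ with $q\ge1$; see~\cite[\S\S\,4.3, 5.2]{Bon10}. By the same vanishing, $f$ factors through the part of~$x$ built from non-positive shifts of the heart. So we may assume that $x\in\cW_0$ and that there is a map $x\to x_0$ with $x_0$ in the heart and with fiber in~$\cW_{-1}$.

The composite $f_0\colon\unit\to x_0$ is given by finitely many classes $e_j\in K^{\mathrm M}_{q_j}(E_j)\otimes k$, with $q_j\ge1$ and $E_j/F$ finite separable. The relation $\{a,a\}=\{a,-1\}$ shows that each $e_j$ is nilpotent modulo~$\rho$. A component of $f_0\pot{m}$ is a product, over some field~$L$, of $m$ classes $\sigma(e_j)$ for $F$-embeddings $\sigma\colon E_j\to L$. There are at most $\sum_j[E_j:F]$ pairs~$(j,\sigma)$. So for $m\gg0$ all components of $f_0\pot{m}$ are divisible by~$\rho^2$. Put $c=\cone(\rho)$. Since $\rho^2\otimes c=0$, we get $f_0\pot{m}\otimes c=0$.

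The fiber $w$ of $x\pot{m}\to x_0\pot{m}$ lies in~$\cW_{-1}$, and $f\pot{m}\otimes c$ factors through a map $c\to w\otimes c$. Iterating this map $r$ times, we see that $f\pot{mr}\otimes t$ factors through an element of
\[
\Hom(t,w\pot{r}\otimes t)=\Hom\big(\unit,(w\pot{r}\otimes c\otimes t^\vee)\otimes\cone(\beta)\big).
\]
For $r\gg0$ this group vanishes by~\eqref{eq:vanishing}.
\end{proof}

With rational coefficients no vanishing like~\eqref{eq:vanishing} is available. Instead we move the morphism in a family.

\begin{Remind}\label{Rmd:Kimura}
Let $\chara(k)=0$. A motive is \emph{odd} if one of its symmetric powers vanishes, and \emph{even} if one of its exterior powers does. Suspension exchanges the two notions, tensor products of even objects are even~\cite{Kim05}, and both classes are closed under extensions~\cite{Gul06}. Any map $h\colon w\to\unit$ with $w$ odd is $\otimes$-nilpotent, since $h\pot{n}$ factors through~$\mathrm{Sym}^n(w)$. The reduced motive of a smooth connected affine curve over an algebraically closed field is odd. Indeed, by the Gysin triangle it is an extension of the motive $h_1$ of the compactification, which is odd~\cite{Kim05}, by copies of~$\unit(1)[1]$.
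\end{Remind}

\begin{Lem}\label{Lem:curve}
Let $\chara(k)=0$ and $F$ be algebraically closed. Let $X$ be a smooth connected affine $F$-variety, $a,b\in X(F)$, and $f\colon\unit\to x$ a map in $\DTM(X;k)$. If $b^*f$ is $\otimes$-nilpotent then so is~$a^*f$.
\end{Lem}

\begin{proof}
Two points lie on an irreducible curve. Normalizing it, we may assume that $X$ is a curve. Replacing $f$ by a power, we assume $b^*f=0$. Let $A=\mot(X)^\vee$, the direct image of the unit of~$X$. It is a commutative algebra in~$\DM(F;k)$. The canonical tensor functor from $A$-modules to $\DM(X;k)$ is fully faithful on the shifts of the~$A(q)$. So it identifies the thick subcategory they generate with $\DTM(X;k)$. Under this identification, $a^*$ and $b^*$ are extension of scalars along two augmentations $A\to\unit$.

Let $B=\unit\otimes_A\unit$ be the pushout of these augmentations. Extending scalars to~$B$ in two ways gives $a^*f\otimes B\cong b^*f\otimes B=0$. So the dual $h\colon(a^*x)^\vee\to\unit$ of~$a^*f$ becomes zero after composition with $\unit\to B$. The skeleta of the bar construction express $B$ as the colimit of $\unit=B_0\to B_1\to\cdots$, with $B_n/B_{n-1}=(\bar A[1])\pot{n}$ and $\bar A=\cone(\unit\to A)$. By compactness $h$ factors through the fiber $(B_n/B_0)[-1]$ of some $\unit\to B_n$. By Reminder~\ref{Rmd:Kimura}, $\bar A$ is odd, so $B_n/B_0$ is even and this fiber is odd. Hence $h$ is $\otimes$-nilpotent.
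\end{proof}

\begin{Prop}\label{Prop:field}
If $\chara(k)=0$ then $\DATM(F;k)$ has a single prime. If $\chara(k)=p>0$ then every prime is pure or is one of the primes $\cL,\cM,\cN$ of Definition~\ref{Def:mixed}.
\end{Prop}

\begin{proof}
Let $\chara(k)=0$. Pull-back along a finite separable extension $E/F$ is faithful, as $\unit$ is a summand of~$\mot(E)$, and purely inseparable extensions do not change rational motivic cohomology. So we may assume $F$ algebraically closed. Then $\cD=\Der_{\mathrm b}(k)$ has one prime. By Lemma~\ref{Lem:family} and Construction~\ref{Cons:gr} it suffices to show that every $f\colon\unit\to x$ with $x\in\cK^+$ is $\otimes$-nilpotent.

Suppose first that $F$ is algebraic over its prime field. By the computations of Borel and Quillen, $\Hm^{n,q}(F;k)=0$ for $q\ge1$ and $n\neq1$. This vanishing formally gives a bounded t-structure on~$\cK^+$ whose heart is the extension closure of the $\unit(q)$, $q\ge1$; see~\cite{Lev93}. It also shows that $f$ factors through the truncation $x'$ of~$x$ built from the $\unit(q)[n]$ with $n\ge1$, and that $\Hom(\unit,x'\otimes x')=0$. So $f\pot{2}=0$.

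In general let $F_0\subseteq F$ be the algebraic closure of the prime field. By continuity, $f$ is the pull-back of a map of the same kind over a smooth connected affine $F_0$-variety~$X_0$, along some $a\in X_0(F)$. Choose $b\in X_0(F_0)$. The previous case applies at~$b$, and Lemma~\ref{Lem:curve} for $X=X_0\times_{F_0}F$ concludes.

Now let $\chara(k)=p$ and let $\cP$ be a prime. If $\cP$ contains neither $\cone(\rho)$ nor $\cone(\beta)$, it is pure by Lemmas~\ref{Lem:nil-p} and~\ref{Lem:family}.

Suppose $\cone(\rho)\in\cP$, so that $p=2$. We apply Lemma~\ref{Lem:family} to $\cK[\rho\inv]$ and the stalk functors of~(M6), indexed by the profinite space of orderings of~$F$. A map of dualizable sheaves which vanishes at a point vanishes nearby. If it vanishes at all points then it vanishes on a finite clopen partition, so it is zero. Hence $\cP$ comes from a real closure, and is of type $\cL$ or~$\cM$ by Reminder~\ref{Rmd:models}.

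Suppose finally $\cone(\beta)\in\cP$ and $\cone(\rho)\notin\cP$. Then $\beta\ne0$, so $\chara(F)\ne p$, and $\cP$ is the preimage of a prime~$\cQ$ of $\Der_{\mathrm b}(\Gamma;k)$. The spectrum of this category is the homogeneous spectrum of~$\Hm^*(\Gamma;k)$; see~\cite[Prop.\,6.5]{Gal19}. If $p=2$, all classes of positive degree are nilpotent modulo~$\rho$ by~(M3), and $\rho$ belongs to the ideal corresponding to~$\cQ$. If $p$ is odd, all classes of positive degree are nilpotent, as one sees from~(M3) after the injective restriction to~$F(\mu_p)$. In both cases $\cQ$ is the closed point~$0$, and $\cP=\cN$.
\end{proof}

\section{Spectrum over a scheme}

We need objects that separate the mixed primes from one another.

\begin{Lem}\label{Lem:test}
\begin{enumerate}[\rm(a)]
\item For every clopen $W\subseteq S_r$ there is an object $x_W\in\cK$ which lies in no pure prime and in no~$\cN(u,\gq)$, and which lies in $\cL(v,\gq)$, respectively in~$\cM(v,\gq)$, if and only if $v\subseteq W$.
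\item For every clopen $W\subseteq S[1/p]$ there is an object $y_W\in\cK$ such that, for all $\gq\ni p$, it lies in no pure prime over~$\gq$ and in no~$\cL(v,\gq)$, it lies in $\cN(u,\gq)$ if and only if $u\subseteq W$, and it lies in $\cM(v,\gq)$ if and only if $\bar v\subseteq W$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) By~(M6) and continuity, $W$ defines an idempotent in $\Hm^{*,*}(S;\bbZ)[\rho\inv]$. Clearing denominators, we find a class $\rho_W\in\Hm^{m,m}(S;\bbZ)$ with $m>0$, divisible by~$\rho$, whose image in $\Hm^{*,*}(\kappa(\alpha);\bbF_2)$ is $\rho^m$ for $\alpha\in W$ and zero for $\alpha\notin W$. It is killed by~$\gr$, and it vanishes modulo~$p$ at geometric points. Take $x_W=\cone(\rho_W)$.

(b) As $\beta$ vanishes on $S\otimes\bbF_p$, it acts by zero on cohomology with supports in this subscheme. So $\Hm^{*,*}(S;\bbF_p)[\beta\inv]\cong\Hm^{*,*}(S[1/p];\bbF_p)[\beta\inv]$. Clearing denominators in the idempotent of~$W$, we find a class $\beta_W$ on~$S$ which restricts to a positive power of~$\beta$ on~$W$ and to zero on $S[1/p]\smallsetminus W$. Take $y_W=\cone(\beta_W)^\flat$. Then $\gr(y_W)=\cone(p)\oplus\cone(p)[1]$, which settles the pure primes. The other claims follow from Lemma~\ref{Lem:flat} and Reminder~\ref{Rmd:models}.
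\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
\emph{Points.} By Propositions~\ref{Prop:fibers} and~\ref{Prop:field} and naturality of~$\gr$, every prime is pure or of type $\cL$, $\cM$ or~$\cN$. The same results show that every prime over a point~$\gp$ of residue characteristic zero is of the form $\gr\inv(\omega(s,\gp))$. Proposition~\ref{Prop:constant} gives the stated parametrization. There are no repetitions, by Lemma~\ref{Lem:test}, by the map to~$\Spec(R)$, and because $\gr\inv(\cA)\cap\cD=\cA$.

\emph{Specializations.} If $\gr\inv(\cA)\subseteq\cP$ then $\cA\subseteq\cP\cap\cD$. The converse holds since $x\in\ideal{\gr(x)}$. This settles specializations to pure primes. The relations~(b) hold by Lemma~\ref{Lem:nakayama} and Reminder~\ref{Rmd:models}.

For~(c) we use realization, as in~\cite{Gal19}. Pulling back to a geometric point of~$u$, we may assume that $S=\Spec(F)$ with $F$ algebraically closed, $\chara(F)\neq p$ and $p\in\gq$. The $p$-adic realization gives an $R$-linear tt-functor from $\cK$ to perfect complexes over $R'=R\otimes\bbZ_p$. Since $R'/p=R/p$, there is a prime $\gq'$ of~$R'$ over~$\gq$, and its image in $\Spc(\cK)$ is~$\cN(u,\gq)$. By flatness there is $\gp'\subseteq\gq'$ over~$\gp$. Its image in~$\Spc(\cK)$ lies over~$\gp$, so it is $\gr\inv(\omega(u,\gp))$. This proves~(c).

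Conversely, let $\cQ\subseteq\cP$ with $\cQ$ mixed and lying over $\gq\ni p$. Then $\cP$ lies over some $\gp\subseteq\gq$. If $\cQ$ is $\cL(v,\gq)$ or $\cM(v,\gq)$, then $\cP$ contains $x_W$ for all $W\supseteq v$, so it is $\cL(v,\gp)$ or~$\cM(v,\gp)$. If $\cQ=\cM(v,\gq)$, the object $y_{S[1/2]}$ excludes the first option. Now let $\cQ=\cN(u,\gq)$. If $p\in\gp$ then $\cP$ contains $y_W$ for all $W\supseteq u$, so it is $\cN(u,\gp)$, or $\cM(v,\gp)$ with $\bar v=u$. If $p\notin\gp$ then $\chara\kappa(\gp)=0$ and $\cP=\gr\inv(\omega(s,\gp))$ for some~$s$. This prime contains $\mot(W)\in\cQ$ for every clopen $W\subseteq S$ disjoint from~$u$. So $s$ and $u$ lie in the same component of~$S$, and we are in case~(c).

\emph{Strata.} The map $\Spc(\gr)$ has a continuous retraction, so it is an embedding. Its image is patch-closed. The stratum of the primes $\cL$ and $\cM$ is the complement of $\supp(\cone(\rho))$. The stratum of the primes~$\cN$ at~$p$ is
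\[
\supp(\cone(p)\otimes\cone(\rho))\smallsetminus\supp(y_{S[1/p]}).
\]
So the mixed strata are constructible. By Lemma~\ref{Lem:test}, the bijection from each of them to the product in the statement is spectral. It reflects specializations by~(b), hence is a homeomorphism.

\emph{Closed subsets.} The criterion is clearly necessary. Let $Z$ satisfy it and let $\cP$ be in the patch closure of~$Z$. By Reminder~\ref{Rmd:tt} it suffices to show $\cP\in Z$. The trace of $Z$ on each stratum is patch-closed. If $\cP$ lies in some $\supp(\cone(p))$ we are done, since that set is patch-open and meets at most three strata. Otherwise $\cP$ is pure, so it is fixed by the spectral map $\sigma\colon\cQ\mapsto\gr\inv(\cQ\cap\cD)$. Thus $\cP$ lies in the patch closure of~$\sigma(Z)$. By~(a) we have $\cQ\sto\sigma(\cQ)$ for all~$\cQ$, so $\sigma(Z)$ is contained in the trace of $Z$ on the pure stratum. Hence $\cP\in Z$.
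\end{proof}

\section{Applications}

\subsection*{Regular schemes}

Corollary~\ref{Cor:fields} is the case $S=\Spec(F)$, $R=\bbZ$ of Theorem~\ref{Thm:main}, together with the description of the primes in characteristic zero given in its proof. For $F$ real closed the pure stratum is $\Spc(\cK(C_2;\bbZ))$, and none of the data depend on~$F$. More generally:

\begin{Cor}\label{Cor:regular}
Let $S$ be regular, noetherian and connected. Then the pure stratum of $\Spc(\DATM(S;R))$ is homeomorphic to $\Spc(\cK(\pi_1(S);R))$.
\end{Cor}

\begin{proof}
Let $T\to S$ be a connected $G$-torsor and let $t\in T^H$, with image $s\in T/H$. A regular system of parameters at~$s$ defines a valuation ring of the function field of~$T/H$, centered at~$s$ and with residue field~$\kappa(s)$. Over its henselization $T\to T/H$ is connected, because the closed fiber is. This gives an $H$-arc through $t$ and the generic point of~$T$. So every $C(H)$ is a point, and $\varphi_G$ is a homeomorphism with inverse~$\Spc(\Phi)$. Now pass to the limit over~$T$.
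\end{proof}

\begin{Exa}
Let $S$ be a non-empty open subscheme of the spectrum of the ring of integers of a number field with $r_1$ real places. Then $\Spc(\DATM(S;\bbZ))$ is obtained from $\Spc(\cK(\pi_1(S);\bbZ))$ by adding one point~$\cN$ for every prime number, invertible on~$S$ or not, and $2r_1$ further points over~$2$.
\end{Exa}

\subsection*{A singular scheme}

\begin{Exa}\label{Exa:ten}
Let $f=y^2+(1+x^2)^2$ and $I=f\cdot\bbR[x,y]$. The scheme $S=\Spec(\bbR+I)$ is the affine plane with the curve $X=\{f=0\}$ contracted to a point~$o$. Every residue field of~$X$ contains $\sqrt{-1}$, and $X_\bbC$ is connected. By Milnor patching, a finite \'etale cover of $T=S_\bbC$ is a cover of~$\bbA^2_\bbC$ with a trivialization over~$X_\bbC$, so it is trivial. Hence $\pi_1(S)=C_2$.

We claim that the constructible subset $\{o\}$ of $T^{C_2}$ is saturated. Suppose that a $C_2$-arc, given by~$V$, contains $o$ and another point. Then $IV$ is a proper ideal and $f\ne0$ in~$V$. So $x$ and $y$ define elements of the fraction field of~$V$ which preserve~$IV$. Let $\mathfrak r=\sqrt{IV}$, a prime ideal. If $x\notin V_{\mathfrak r}$ then some power of $1/x$ lies in~$IV$, which gives $1\in IV$. So $x$, and likewise~$y$, lies in~$V_{\mathfrak r}$. Thus $\Spec\kappa(\mathfrak r)$ maps to~$X$ and the fiber over~$\mathfrak r$ is disconnected, a contradiction.

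All other fixed points are regular, hence linked to the generic point as in Corollary~\ref{Cor:regular}. So $C(C_2)$ has two points and $C(1)$ has one. By Theorem~\ref{Thm:Artin}, $\DAM(S;\bbF_2)$ has five primes, whereas $\cK(\pi_1(S);\bbF_2)$ has three. Since $f\ge1$ on~$\bbR^2$, the space $S_r$ has two components. So $\Spc(\DATM(S;\bbF_2))$ has ten points. It consists of two copies of the six-point space, glued along the closure of~$\cN$.
\end{Exa}

\subsection*{Constructible motives}

One can also allow ramification. Let $\cK_c(S)$ be the thick subcategory of $\DM(S;R)$ generated by the $\mot(X)(q)$ for all finitely presented \'etale $X\to S$. It is usually not rigid. Consider the finite chains of closed subsets of~$S$, with quasi-compact complements, whose successive differences are affine and partition~$S$. For such a chain~$\tau$, let $S_\tau$ be the disjoint union of the reduced differences. The limit $S^c$ of the $S_\tau$ under refinement is an affine scheme whose underlying space is $S$ with the patch topology, with the same residue fields.

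\begin{Cor}
Pull-back induces a homeomorphism
\[
\Spc(\DATM(S^c;R))\cong\Spc(\cK_c(S))
\]
and a bijection on tt-ideals. So Theorems~\ref{Thm:main} and~\ref{Thm:Artin} for~$S^c$ describe the spectrum of~$\cK_c(S)$.
\end{Cor}

\begin{proof}
A finitely presented \'etale map is finite over each residue field, hence over some~$S_\tau$. So pull-back lands in $\DATM(S^c;R)$, which is the colimit of the $\DATM(S_\tau;R)$. Let $i\colon Z\to S$ be a piece of some~$S_\tau$. \'Etale $Z$-schemes lift Zariski-locally to~$S$, so $\cK_c(Z)$ is generated by the image of~$i^*$. By localization, extension by zero $i_!$ therefore maps $\cK_c(Z)$ to~$\cK_c(S)$.

An object $(x_Z)_Z$ over~$S_\tau$ is the pull-back of $\bigoplus_Z i_!x_Z$, so our functor is essentially surjective. Suppose $x,y\in\cK_c(S)$ satisfy $x\in\ideal{y}$ over~$S^c$. This already holds over some~$S_\tau$. The projection formula gives $i_!i^*x\in\ideal{y}$ for every piece, and then $x\in\ideal{y}$ by localization. These two properties imply that taking preimages is a bijection on tt-ideals, which matches primes and supports.
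\end{proof}

\end{document}
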